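\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\HS}{\mathfrak S^2}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\sw}{\mathsf w}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\title[Infinitely many fermions around an impurity]{On the scattering problem for infinitely many fermions around an impurity with bound states}
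\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Hartree dynamics of infinitely many fermions in $\R^3$ at positive temperature, in the field of a localized impurity. The equilibrium is then spatially inhomogeneous and may contain any number of bound states. For repulsive short-range interactions and an open dense set of impurity potentials, with no restriction on the size of either, we prove that small localized perturbations of the equilibrium are damped and scatter. The limit is a nearby stationary state in which the occupation numbers of the bound states need not be thermal. Neither a Penrose condition nor a Fermi golden rule is assumed. Both follow from the fact, proved here, that the gas absorbs energy from every oscillating potential.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the long-time behavior of an infinite Fermi gas in $\R^3$ that starts near thermal equilibrium in the field of an impurity. We prove Landau damping and scattering around such equilibria, for impurities of arbitrary strength. This carries the theory of Lewin and Sabin \cite{LS2} and of Chen, Hong and Pavlovi\'c \cite{CHP2} beyond translation-invariant backgrounds.

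We begin with the model. In mean-field theory, finitely many fermions with pair potential $w$ in an external potential $W$ are described by orthonormal orbitals solving
\[
i\partial_t\psi_j=(-\Delta+W+w*\rho)\psi_j,\qquad \rho=\sum_j|\psi_j|^2 .
\]
This system is a closed equation for the density matrix $\gamma=\sum_j|\psi_j\ra\la\psi_j|$, whose density is $\rho_\gamma(x)=\gamma(x,x)$. In an infinite gas, $\gamma$ is bounded but not compact. Far from the impurity it should look like $\gamma_f=f(-\Delta)$, which has a constant density $\rho_f$. The basic example is the Fermi--Dirac function $f(E)=(e^{(E-\mu)/T}+1)^{-1}$. Subtracting a constant from the Hamiltonian, we arrive at
\begin{equation}\label{Hartree}
i\partial_t\gamma=\big[-\Delta+W+w*(\rho_\gamma-\rho_f),\,\gamma\big].
\end{equation}
The equilibrium state is the solution of the self-consistent equations
\begin{equation}\label{Gibbs}
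\gamma_*=f(H_*),\qquad H_*=-\Delta+V_*,\qquad V_*=W+w*(\rho_{\gamma_*}-\rho_f).
\end{equation}

When $W=0$ we have $\gamma_*=\gamma_f$, and much is known. The Cauchy problem was solved in \cite{LS1,CHP1}. Scattering of small perturbations was proved in \cite{LS2} for $d=2$ and studied in \cite{CHP2} for $d\ge3$. Collot and de Suzzoni \cite{CdS} and Hadama \cite{Ha} treated singular interactions, and Borie, Hadama and Sabin \cite{BHS} reached critical regularity in all dimensions $d\geq3$. Decay rates were obtained by You \cite{Yo} and Smith \cite{Sm}, and a small exchange term was included in \cite{CDSM,NY2}. All of these works use translation invariance to diagonalize the linear response in the wave number.

Much less is known for inhomogeneous equilibria, a problem singled out by Nguyen and You \cite[Section 1.3]{NY2}. Static defects have been analyzed in \cite{CDL,Le}, and the Cauchy problem for a defect in a crystal in \cite{CS}. For the classical Vlasov equation, linear results can be found in \cite{De,HRSS}. We are not aware of an earlier proof of nonlinear asymptotic stability for an inhomogeneous equilibrium of \eqref{Hartree}. Two difficulties arise. The linear response is no longer a Fourier multiplier, so there is no dispersion function to inspect. Moreover, $H_*$ can have bound states, and particles in these states do not disperse.

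To state the results we need some notation. Put $\Lambda=1-\Delta$ and $H_V=-\Delta+V$. Let $\cX$ be the space of real $V$ with $\la x\ra^4V\in H^2(\R^3)$. We write $\HS$ for the Hilbert--Schmidt class and $\|\cdot\|$ for the operator norm on $L^2$. The spaces $\cH$ and $\Sigma$ consist of self-adjoint operators, with norms
\[
\|Q\|_{\cH}=\|\Lambda Q\|_{\HS},\qquad \|Q\|_\Sigma=\|\la x\ra^2\Lambda Q\|_{\HS}.
\]
Throughout the paper we make two assumptions.

\smallskip\noindent
$(i)$ (\emph{Assumption on $f$.}) The function $f:\R\to(0,1]$ is smooth, $f'<0$, and $f$ decays rapidly at $+\infty$ together with its derivatives.

\smallskip\noindent
$(ii)$ (\emph{Assumption on $w$.}) The potential $w$ is real, even and not identically zero, $\hat w\ge0$, and $\la x\ra^4\Lambda w$ is a finite measure.

\smallskip\noindent
The Fermi--Dirac function at any $T>0$ satisfies $(i)$, and every repulsive Yukawa potential satisfies $(ii)$.

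We call $V\in\cX$ \emph{non-degenerate} if zero is neither an eigenvalue nor a resonance of $H_V$, the negative eigenvalues $E_1<\dots<E_N$ are simple, and the differences $E_j-E_l$, $j\ne l$, are pairwise distinct. The case $N=0$ is allowed. Our first statement describes the stationary states.

\begin{proposition}[Stationary states]\label{prop:stat}
\textup{(a)} For every $W\in\cX$, the system \eqref{Gibbs} has a unique solution $V_*\in\cX$. The map $W\mapsto V_*$ is a homeomorphism of $\cX$, and $V_*$ is non-degenerate for an open dense set of $W$.

\textup{(b)} Let $V_*$ be non-degenerate, with eigenvalues $E_j^*$ and real normalized eigenfunctions $\phi_j^*$, and put $n^*=(f(E_j^*))_{j=1}^N$. For $n$ near $n^*$ in $\R^N$ there are stationary solutions of \eqref{Hartree} of the form
\[
\gamma_n=f(H_n)\mathbf 1_{[0,\infty)}(H_n)+\sum_{j=1}^Nn_j|\phi_j^n\ra\la\phi_j^n|,\qquad H_n=-\Delta+V_n,
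\]
where the $\phi_j^n$ are the bound states of $H_n$ and $\gamma_{n^*}=\gamma_*$. The maps $n\mapsto V_n,\phi_j^n\in\cX$ and $n\mapsto\gamma_n-\gamma_f\in\Sigma$ are $C^1$.
\end{proposition}

The main result is that this family attracts all nearby solutions.

\begin{theorem}\label{thm:main}
Assume $(i)$ and $(ii)$, let $W\in\cX$ be such that $V_*$ is non-degenerate, and let $1<a<\frac32$. There are $\epsilon_0,C>0$ with the following property. If $\epsilon:=\|Q_0\|_\Sigma\le\epsilon_0$, then \eqref{Hartree} has a unique global solution with $\gamma(0)=\gamma_*+Q_0$ and $\gamma-\gamma_f\in C(\R;\cH)$. There exist $n^\pm\in\R^N$ and $Q_\pm\in\cH$ such that, for $\pm t\ge0$,
\begin{gather}
\|\rho_{\gamma(t)}-\rho_{\gamma_{n^\pm}}\|_{L^2}+\big\|\la x\ra^{-2}(\gamma(t)-\gamma_{n^\pm})\la x\ra^{-2}\big\|\le C\epsilon\la t\ra^{-a},\label{damping}\\
\big\|\gamma(t)-\gamma_{n^\pm}-e^{-itH_{n^\pm}}Q_\pm e^{itH_{n^\pm}}\big\|_{\cH}\le C\epsilon\la t\ra^{1-a}.\label{scattering}
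\end{gather}
The final occupation numbers satisfy
\begin{equation}\label{occupation}
\big|n_j^\pm-f(E_j^*)-\la\phi_j^*,Q_0\phi_j^*\ra\big|\le C\epsilon^2 .
\end{equation}
\end{theorem}

\begin{remark}
$(i)$ No smallness is imposed on $W$, on $w$ or on the density of the gas. Since the values of $f$ on the negative axis are free, the theorem also covers non-thermal equilibria with any occupation numbers $1>n_1>\dots>n_N>f(0)$.

$(ii)$ If $N=0$, the gas returns to $\gamma_*$. If $N\ge1$, in general it does not: by \eqref{occupation}, a small excess of particles in a bound state stays there. On the other hand, \eqref{damping} shows that the coherences between different bound states decay. This is caused by the interaction, since for $w=0$ they oscillate forever. The theorem applies in particular after a small sudden change of the impurity potential, because the equilibrium depends continuously on $W$ in the norm of $\Sigma$.

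$(iii)$ There are two main new ingredients. Lemma \ref{lem:K} shows that the impurity changes the linear response by a compact operator that is integrable in time, although the response itself is not. Lemma \ref{lem:absorb} shows that the response is strictly dissipative at every nonzero frequency. Its proof adapts the high-velocity method of Enss and Weder \cite{EW}. This lemma takes the place of the Fermi golden rule, which is normally a hypothesis in work on return to equilibrium \cite{JP} and on nonlinear Schr\"odinger equations with several bound states \cite{SW}.

$(iv)$ Several other tools are borrowed. We regard operator kernels as Hilbert space valued functions, as in \cite{CHP1,CdS}. The dispersive norms come from \cite{RSS}, and the use of an operator-valued Wiener lemma is inspired by \cite{BG}. Choosing the reference state at the final time is an idea of Buslaev and Perelman \cite{BP}.

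$(v)$ We do not reach the exponent $a=\frac32$, which is the decay rate of the free density. Degenerate eigenvalues, threshold resonances, zero temperature and the unscreened Coulomb interaction are not covered.
\end{remark}

\section{Outline of the proof of Theorem \ref{thm:main}}\label{sec:outline}

We first show that an integrable density implies scattering. We then derive a Volterra equation for the density and the coherences between bound states. Only $t\ge0$ is discussed, since $\overline{\gamma(-t)}$ solves \eqref{Hartree} whenever $\gamma(t)$ does. Implicit constants are uniform for $n$ near $n^*$.

\subsection{An integrable density implies scattering}
Fix $n$ near $n^*$, and write $H,E_j,\phi_j$ for $H_n$, its eigenvalues and its eigenfunctions. The perturbation $Q=\gamma-\gamma_n$ solves
\begin{equation}\label{Qeq}
i\partial_tQ=[H,Q]+[V,\gamma_n+Q],\qquad V=\sw\rho_Q,
\end{equation}
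where $\sw$ denotes convolution with $w$. The group $Q\mapsto e^{-itH}Qe^{itH}$ is strongly continuous and uniformly bounded on $\cH$. By assumption $(ii)$ and the elementary bounds \eqref{rows}--\eqref{Leibniz} below,
\begin{equation}\label{basic}
\|V\|_{H^2}\lesssim\|\rho_Q\|_{L^2}\lesssim\|Q\|_\cH,\qquad
\|i[V,\gamma_n+Q]\|_\cH\lesssim\|V\|_{H^2}(1+\|Q\|_\cH).
\end{equation}
Here we used that $\gamma_f$ is convolution with a Schwartz function and that $\gamma_n-\gamma_f\in\cH$. Thus \eqref{Qeq}, in Duhamel form, has a unique maximal solution in $C_t\cH$, which continues as long as $\|Q\|_\cH$ stays bounded. The resulting $\gamma(t)$ does not depend on $n$.

\begin{lemma}\label{lem:scatter}
Suppose that $\|Q(0)\|_\cH\lesssim1$ and $I:=\int_0^T\|\rho_Q\|_{L^2}\,dt\lesssim1$. Then $\|Q(t)\|_\cH\lesssim\|Q(0)\|_\cH+I$ on $[0,T)$. If $T=\infty$, there is $Q_+\in\cH$ with
\[
\|Q(t)-e^{-itH}Q_+e^{itH}\|_\cH\lesssim\int_t^\infty\|\rho_Q(s)\|_{L^2}\,ds .
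\]
\end{lemma}

\begin{proof}
By \eqref{basic}, the time derivative of $e^{itH}Q(t)e^{-itH}$ has $\cH$ norm at most $C\|\rho_Q\|_{L^2}(1+\|Q\|_\cH)$. Apply Gronwall's inequality, and then integrate from $t$ to $\infty$.
\end{proof}

\subsection{Set-up for the continuity argument}
Let $P_b=\sum_j|\phi_j\ra\la\phi_j|$ and $P_c=1-P_b$. Put
\[
A_t=e^{-itH}P_c,\qquad A_t^0=e^{it\Delta},\qquad \omega_{jl}=E_j-E_l,
\]
and
\[
u_j=P_cQ\phi_j,\qquad z_{jl}=\la\phi_j,Q\phi_l\ra,\qquad V_{jl}=\la\phi_j,V\phi_l\ra .
\]
Writing $\rho[C]$ for the density of an operator $C$, we have
\begin{equation}\label{blocks}
\rho_Q=\rho[P_cQP_c]+2\re\sum_ju_j\phi_j+\sum_jz_{jj}\phi_j^2+Z,\qquad Z:=\sum_{j\ne l}z_{jl}\phi_j\phi_l .
\end{equation}
The matrix $(z_{jl})$ satisfies
\begin{equation}\label{zeq}
i\partial_tz_{jl}=\omega_{jl}z_{jl}+(n_l-n_j)V_{jl}+q_{jl},\qquad q_{jl}:=\la\phi_j,[V,Q]\phi_l\ra .
\end{equation}

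For $P_cQP_c$ we use the ordinary Duhamel formula. For $u_j$ that formula contains the term $QV\phi_j$, which is not localized in space. We avoid it by using the full propagator $U(t,s)$ of $H+V(t)$ on the right. Differentiating $A_{t-s}Q(s)U(s,t)$ in $s$ gives
\begin{equation}\label{onesided}
P_cQ(t)=A_tQ(0)U(0,t)-i\int_0^tA_{t-s}\big([V,\gamma_n]+VQ\big)(s)\,U(s,t)\,ds .
\end{equation}
Hence $u_j=-i\int_0^te^{i(t-s)E_j}A_{t-s}[V(s),\gamma_n]\phi_j\,ds+v_j$, where
\begin{equation}\label{vj}
\begin{aligned}
v_j(t)={}&A_tQ(0)U(0,t)\phi_j-i\int_0^tA_{t-s}V(s)Q(s)U(s,t)\phi_j\,ds\\
&-i\int_0^tA_{t-s}[V(s),\gamma_n]\big(U(s,t)-e^{i(t-s)H}\big)\phi_j\,ds .
\end{aligned}
\end{equation}

Define the linear response, without its bound--bound block, by
\begin{equation}\label{chi}
\chi(t)V=-i\rho\Big[e^{-itH}\big([V,\gamma_n]-P_b[V,\gamma_n]P_b\big)e^{itH}\Big].
\end{equation}
With $\star$ denoting convolution in time over $[0,t]$, the identity \eqref{blocks} becomes
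\begin{equation}\label{rhoeq}
\rho_Q=\chi\star V+Z+S,\qquad S=S_0+S_1+S_2,
\end{equation}
where
\begin{gather*}
S_0(t)=\rho[A_tQ(0)A_{-t}],\qquad S_1(t)=2\im\int_0^t\rho[A_{t-s}V(s)Q(s)A_{s-t}]\,ds,\\
S_2=2\re\sum_jv_j\phi_j+\sum_jz_{jj}\phi_j^2 .
\end{gather*}

Let $\chi_0(t)V=-i\rho[A_t^0[V,\gamma_f]A^0_{-t}]$ be the response of the homogeneous gas, and put $K=\chi-\chi_0$. Let $G(t)$ be the Fourier multiplier that solves $G=\chi_0\sw+\chi_0\sw\star G$. Then \eqref{rhoeq} reads $\rho_Q=(1+G\star)(K\star V+Z+S)$. We take as unknown
\[
y=\big(r,(z_{jl})_{j\ne l}\big)\in\cY:=L^2\oplus\mathbb C^{N(N-1)},\qquad r=\rho_Q-Z,
\]
so that $V=\sw(r+Z)$. To obtain an integrable kernel for $z_{jl}$, we add and subtract a damping term in \eqref{zeq}. With $e_{jl}(t)=e^{-(1+i\omega_{jl})t}$, the result is
\begin{equation}\label{system}
\begin{aligned}
r&=(K+G\star K)\star V+G\star Z+\big\{S+G\star S\big\},\\
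z_{jl}&=e_{jl}\star\big(z_{jl}-i(n_l-n_j)V_{jl}\big)+\big\{e_{jl}z_{jl}(0)-ie_{jl}\star q_{jl}\big\}.
\end{aligned}
\end{equation}
We abbreviate this system as
\begin{equation}\label{Volterra}
y=\cK_n\star y+\cS,
\end{equation}
where $\cS$ collects the terms in braces.

Section \ref{sec:linear} inverts $1-\cK_n\star$ on functions that decay like $\la t\ra^{-a}$, and Section \ref{sec:nonlinear} estimates $\cS$. The diagonal entries $z_{jj}$ are not damped, but their derivatives are quadratic. In Section \ref{sec:proof} we therefore choose $n$ so that they vanish at the final time.

\section{Dispersive estimates for density functions}

\subsection{Notation}
We write $\hat u(k)=\int e^{-ik\cdot x}u\,dx$, and inner products are antilinear in the first argument. Put $\cE=L^1\cap L^2$, $\cE'=L^2+L^\infty$ and $L^2_4=\la x\ra^{-4}L^2$. Note that $\cX\subset L^1\cap L^\infty$ and that $\sw$ maps real functions in $L^2_4$ boundedly into $\cX$.

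The density of a locally trace class operator is defined by $\int\psi_1\psi_2\,\rho[C]=\Tr(\psi_1C\psi_2)$ for bounded, compactly supported $\psi_1,\psi_2$. It satisfies $\rho[C^*]=\overline{\rho[C]}$. An operator $B:L^2\to L^\infty$ has a kernel with $\sup_x\|B(x,\cdot)\|_{L^2}=\|B\|_{2\to\infty}$. Therefore
\begin{equation}\label{rows}
\|uB\|_{\HS}\le\|u\|_{L^2}\|B\|_{2\to\infty},\qquad\|\rho[BC]\|_{L^2}\le\|B\|_{2\to\infty}\|C\|_{\HS}.
\end{equation}
Taking $B=\Lambda^{-1}$ gives
\begin{equation}\label{trace}
\|\rho[C]\|_{L^2}\lesssim\min\big\{\|\Lambda C\|_{\HS},\|C\Lambda\|_{\HS}\big\}.
\end{equation}

Let $\|C\|_\cM$ be the $\cE$ norm of the function $x\mapsto\|C(x,\cdot)\|_{L^2}$. Then
\[
\|CB\|_\cM\le\|C\|_\cM\|B\|,\qquad\|C\|_{L^2\to\cE}\le\|C\|_\cM\lesssim\|\la x\ra^2C\|_{\HS}.
\]
The product of two $H^2$ functions, one of which may be Hilbert space valued, lies in $H^2\cap W^{2,1}$. Hence
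\begin{equation}\label{Leibniz}
\|\Lambda V\Lambda^{-1}\|_{L^2\to\cE}\lesssim\|V\|_{H^2},\qquad\|\Lambda VC\|_\cM\lesssim\|V\|_{H^2}\|\Lambda C\|_{\HS}.
\end{equation}

Finally, given a Schr\"odinger operator $H$ with potential in $\cX$ and a complex function $u\in L^2\cap L^\infty$, we define a positive measure on $\R^2$ by
\begin{equation}\label{nu}
\nu_u(I\times I')=\|\mathbf 1_I(H)\,u\,\mathbf 1_{I'}(H)\|_{\HS}^2 .
\end{equation}
It is the joint spectral measure of left and right multiplication by $H$. It is symmetric, because $H$ is real and transposition preserves the norm of $\HS$. By \eqref{rows}, $\int\la E'\ra^{-2}d\nu_u(E,E')<\infty$.

\subsection{Functions of Schr\"odinger operators}
All our operators are bounded below. After a cutoff below their spectra, we may treat $f$ as a Schwartz function.

\begin{lemma}\label{lem:calculus}
Let $F$ be a real Schwartz function and $V,V'\in\cX$. The constants below depend only on $F$ and on the $L^2$ norms of $V$ and $V'$.

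\textup{(a)} For $s\in\{2,4\}$,
\[
\big\|\la x\ra^s\Lambda\big(F(H_V)-F(H_{V'})\big)\la x\ra^{4-s}\big\|_{\HS}\lesssim\|V-V'\|_{L^2_4}.
\]
The map $V\mapsto F(H_V)-F(H_0)$ is $C^1$ for these norms.

\textup{(b)} The derivative $\cR_V$ of $V\mapsto\rho[F(H_V)-F(H_0)]$ extends to a bounded self-adjoint operator on $L^2$. It satisfies
\[
\la u,\cR_Vu\ra=\int\frac{F(E)-F(E')}{E-E'}\,d\nu_u(E,E'),
\]
where the quotient means $F'(E)$ on the diagonal. If $m=\la\theta x\ra^4$ and $0<\theta\le1$, then $\|m\cR_Vm^{-1}-\cR_V\|\lesssim\theta$.
\end{lemma}

\begin{proof}
Let $R_V=(H_V-\zeta)^{-1}$ and $\kappa=\la\zeta\ra/|\im\zeta|$. The Helffer--Sj\"ostrand formula gives $F(H_V)=\int R_V\,d\mu(\zeta)$, where $\mu$ is a complex measure for which every power of $\kappa$ is integrable. We have $\|\Lambda R_V\|\lesssim\kappa$. The commutator $[H_V,\la\theta x\ra]$ is a first-order operator with coefficients $O(\theta)$. Commuting one power of the weight at a time, we obtain
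\begin{equation}\label{weighted}
\big\|\Lambda\big(\la\theta x\ra^sR_V\la\theta x\ra^{-s}-R_V\big)\big\|\lesssim\theta\kappa^5,\qquad s\in\mathbb Z,\ |s|\le4 .
\end{equation}
By the resolvent identity, the operator in (a) is the integral of
\[
-\big(\la x\ra^s\Lambda R_V\la x\ra^{-s}\big)\cdot\la x\ra^4(V-V')\cdot\big(\la x\ra^{s-4}R_{V'}\la x\ra^{4-s}\big).
\]
The first factor is bounded and the last maps $L^2$ to $L^\infty$, so \eqref{rows} gives the estimate. One more application of the resolvent identity gives continuous differentiability, with $\cR_Vu=-\int\rho[R_VuR_V]\,d\mu$.

By \eqref{rows} and \eqref{trace}, $\cR_V$ is bounded on $L^2$. The formula for its quadratic form follows from $\Tr(\bar uR_VuR_V)=\int(E-\zeta)^{-1}(E'-\zeta)^{-1}d\nu_u$. Lastly, $m\cR_Vm^{-1}u=-\int\rho[mR_Vm^{-1}uR_V]\,d\mu$, and \eqref{weighted} applies.
\end{proof}

\subsection{Dispersive estimates}
We use the following theorem of Goldberg and Schlag \cite{GS}. If $|V(x)|\lesssim\la x\ra^{-\beta}$ on $\R^3$ with $\beta>3$, and zero is neither an eigenvalue nor a resonance of $H_V$, then $\|e^{-itH_V}P_{ac}\|_{L^1\to L^\infty}\lesssim|t|^{-3/2}$. For such $V$ there are finitely many eigenvalues, all negative, and there is no singular continuous spectrum \cite{RS}. We need a version that is locally uniform in $V$.

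\begin{lemma}\label{lem:disp}
Let $V_*$ be non-degenerate with $N$ eigenvalues. For $V$ near $V_*$ in $\cX$, the operator $H_V$ has exactly $N$ eigenvalues. They are simple, and the real normalized eigenfunctions are $C^1$ functions of $V$ with values in $\cX$. With $A_t=e^{-itH_V}P_c$, we have uniformly in $V$
\begin{equation}\label{disp}
\|A_t\|_{\cE\to\cE'}+\|A_t\Lambda^{-1}\|_{\cE\to L^\infty}\lesssim\la t\ra^{-3/2}.
\end{equation}
\end{lemma}

\begin{proof}
Choose $\vartheta_j\in C_c^\infty((-\infty,0))$, with disjoint supports, equal to $1$ near $E_j^*$. For $V$ near $V_*$ the operator $\vartheta_j(H_V)$ is a rank-one spectral projection. Lemma \ref{lem:calculus}(a) gives the regularity of its eigenfunction. Let $P_b=\sum_j\vartheta_j(H_V)$ and $u(t)=e^{-itH_V}(1-P_b)u_0$. Marking the objects of $H_*$ with a star, we have
\[
u(t)=(P_b^*-P_b)u(t)+A_t^*(1-P_b)u_0-i\int_0^tA^*_{t-s}(V-V_*)u(s)\,ds .
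\]
The operators $P_b^*-P_b$ and $V-V_*$ have small norm from $\cE'$ to $\cE$. By \cite{GS} and unitarity, $\|A_t^*\|_{\cE\to\cE'}\lesssim\la t\ra^{-3/2}$. The first and third terms can therefore be absorbed in $\sup_{|t|\le T}\la t\ra^{3/2}\|u(t)\|_{\cE'}$, for any $T$. This proves the first bound and shows that there are no other eigenvalues.

For the second bound, take $c$ large and write $A_t\Lambda^{-1}=(H_V+c)^{-1}A_t(H_V+c)\Lambda^{-1}$. The factor $(H_V+c)\Lambda^{-1}$ is bounded on $\cE$. By a Neumann series, $(H_V+c)^{-1}$ maps $\cE'$ to $L^\infty$.
\end{proof}

We measure densities at time $t$ in the norm
\[
\|u\|_{(t)}=\la t\ra^{3/2}\|u\|_{L^2}+\|\hat u\|_{L^\infty}.
\]

\begin{lemma}[Decay of density functions]\label{lem:density}
We have
\begin{gather}
\|\rho[A_tC]\|_{(t)}+\|\rho[A_t^0C]\|_{(t)}\lesssim\|\Lambda C\|_\cM,\label{left}\\
\|\rho[A_t^0C\Lambda^{-1}]\|_{(t)}\lesssim\|C\|_\cM .\label{right}
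\end{gather}
\end{lemma}

\begin{proof}
Any $B$ with $\|B\|_\cM=1$ factors as $B=m\widetilde B$, with $\|m\|_{L^2},\|m\|_{L^\infty}\le1$ and $\|\widetilde B\|_{\HS}\le\sqrt2$. Indeed, take $m(x)=\min\{1,\|B(x,\cdot)\|_{L^2}^{1/2}\}$.

For \eqref{left}, factor $\Lambda C$ in this way, so that $A_tC=(A_t\Lambda^{-1}m)\widetilde B$. By \eqref{disp}, the first factor has norm $O(\la t\ra^{-3/2})$ from $L^2$ to $L^\infty$, and \eqref{rows} gives the $L^2$ bound. The same factor is bounded in $\HS$. Thus $A_tC$ is bounded in the trace class, and its density is bounded in $L^1$. The argument for $A^0_t$ is identical.

For \eqref{right}, factor $C=m\widetilde B$. The $L^2$ bound follows from \eqref{trace} if $|t|\le1$, and from $\|A_t^0m\|_{2\to\infty}\lesssim|t|^{-3/2}$ if $|t|\ge1$. The $\HS$ norm of $\Lambda^{-1}e^{ik\cdot x}A_t^0m$ is a constant multiple of $\|m\|_{L^2}$, independently of $k$ and $t$. Hence, for Schwartz $\psi$,
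\[
\Big|\int\psi\,\rho[A_t^0C\Lambda^{-1}]\Big|=\big|\Tr(\Lambda^{-1}\psi A_t^0m\widetilde B)\big|\lesssim\|\hat\psi\|_{L^1}.
\]
This is the bound on the Fourier transform.
\end{proof}

\section{Stationary states}

\begin{lemma}\label{lem:static}
In the setting of Lemma \ref{lem:calculus}, suppose that $\cR_V\le0$. For $0\le s\le1$, the operator $1-s\cR_V\sw$ is invertible on $L^2_4$. The norm of its inverse is bounded in terms of $F$, $w$ and $\|V\|_{L^2}$.
\end{lemma}

\begin{proof}
On $L^2$ the inverse is $1+s\cR_V\sw^{1/2}(1-s\sw^{1/2}\cR_V\sw^{1/2})^{-1}\sw^{1/2}$, of norm at most $1+\|\cR_V\|\|\sw\|$. Conjugation by $\la\theta x\ra^4$ changes $\cR_V$ by $O(\theta)$. It also changes $\sw$ by $O(\theta)$, because $\la x\ra^4w\in L^1$. Take $\theta$ small and use a Neumann series.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:stat}]
\emph{Existence and uniqueness.} Put $\varrho(V)=\rho[f(H_V)-\gamma_f]$. Since $f'<0$, its derivative is nonpositive, so
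\begin{equation}\label{monotone}
\la V-V',\varrho(V)-\varrho(V')\ra\le0 .
\end{equation}
If $V,V'$ both solve \eqref{Gibbs}, then $V-V'=\sw h$ with $h=\varrho(V)-\varrho(V')$. Hence $\la\sw h,h\ra\le0$, and $V=V'$.

For existence, consider the equation $h=\varrho(W+s\sw h)$ in $L^2_4$, for $0\le s\le1$. At $s=0$ its solution is $h_0=\varrho(W)$. By Lemma \ref{lem:static} and the implicit function theorem, this solution continues in $s$. Along the branch, \eqref{monotone} gives $\la\sw h,h-h_0\ra\le0$, and so $\la\sw h,h\ra\le\la\sw h_0,h_0\ra$. Thus $V=W+s\sw h$ stays bounded in $L^2$. Consequently
\[
\partial_sh=(1-s\cR_V\sw)^{-1}\cR_V\sw h
\]
satisfies $\|\partial_sh\|_{L^2_4}\le C\|h\|_{L^2_4}$ with a uniform $C$, and the branch reaches $s=1$. The implicit function theorem also shows that $V_*$ depends continuously on $W$. The inverse map $V\mapsto V-\sw\varrho(V)$ is continuous as well.

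\emph{Genericity.} It suffices to show that non-degenerate potentials are open and dense in $\cX$. Zero is neither an eigenvalue nor a resonance precisely when $-1$ is not an eigenvalue of the compact operator $(-\Delta)^{-1}V$ on $L^\infty$. This condition is open, and Lemma \ref{lem:disp} gives openness of the other conditions.

For density, start from $V\in C_c^\infty$ and multiply it by a constant close to $1$ to achieve the condition at zero. By the Birman--Schwinger principle, the number of eigenvalues is then constant near $V$. A multiple eigenvalue can be split by first-order perturbation theory, since real orthonormal functions cannot satisfy both $\phi^2\equiv\phi'^2$ and $\phi\phi'\equiv0$. So we may assume that all eigenvalues are simple.

A coincidence of two differences is then a relation $E_j+E_l=E_{j'}+E_{l'}$ with $\{j,l\}\cap\{j',l'\}=\emptyset$. Its derivative with respect to $V$ is $\phi_j^2+\phi_l^2-\phi_{j'}^2-\phi_{l'}^2$. Expanding in spherical harmonics outside the support of $V$, and using unique continuation, we find
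\[
\int_{|x|=R}\phi_j^2\,dS=(c_j+o(1))e^{-2\sqrt{-E_j}\,R},\qquad c_j>0 .
\]
These rates are distinct, so the derivative is not zero. Finitely many small perturbations in $C_c^\infty$ thus remove all coincidences.

\emph{The family $\gamma_n$.} With $\vartheta_j$ as in the proof of Lemma \ref{lem:disp}, put
\[
F_n=\Big(1-\sum_j\vartheta_j\Big)f+\sum_jn_j\vartheta_j .
\]
We solve $h=\rho[F_n(H_{W+\sw h})-\gamma_f]$ near $(n,h)=(n^*,\varrho(V_*))$. On the spectrum of $H_*$ we have $F_{n^*}=f$ and $F'_{n^*}\le0$. Hence the corresponding $\cR_{V_*}$ is nonpositive, and Lemma \ref{lem:static} lets us apply the implicit function theorem. Set $V_n=W+\sw h$ and $\gamma_n=F_n(H_n)$. This state commutes with its own mean-field Hamiltonian $H_n$. Lemmas \ref{lem:calculus} and \ref{lem:disp} give its form and regularity.
\end{proof}

We record two consequences. Since $\gamma_n-\gamma_f$ maps $L^2$ to $\cE$, the operator $\gamma_n$ is bounded on $\cE$. Hence
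\begin{equation}\label{commutator}
\|[V,\gamma_n]\|_{L^2\to\cE}\lesssim\|V\|_{H^2}.
\end{equation}
Also, \eqref{disp} gives the local decay estimate
\begin{equation}\label{local}
\|\la x\ra^{-2}A_tV\|\lesssim\la t\ra^{-3/2}\|V\|_{H^2}.
\end{equation}

\section{Linear response theory: invertibility of $(1-\cK_n\star)$}\label{sec:linear}

This section proves the following estimate.

\begin{proposition}\label{prop:linear}
For $n$ near $n^*$ and any $T>0$, every continuous solution of \eqref{Volterra} on $[0,T]$ satisfies
\[
\sup_{t\le T}\la t\ra^a\|y(t)\|_\cY\lesssim\sup_{t\le T}\la t\ra^a\|\cS(t)\|_\cY .
\]
\end{proposition}

We denote the Laplace transform by $\widetilde\cK(\lambda)=\int_0^\infty e^{i\lambda t}\cK(t)\,dt$, for $\im\lambda\ge0$.

\subsection{Volterra equations}
The operator-valued Paley--Wiener theorem \cite{Gr}, \cite[Chapter 0]{Pr} states the following. Let $X$ be a Banach space and $\cK^0\in L^1(\R_+;\mathcal B(X))$. If $1-\widetilde{\cK^0}(\lambda)$ is invertible whenever $\im\lambda\ge0$, then the inverse of $1-\cK^0\star$ is the identity plus convolution with a kernel in $L^1(\R_+;\mathcal B(X))$.

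\begin{lemma}\label{lem:Volterra}
Let $\cK^0$ be as above, $b>1$ and $B>0$. There are $\eta,C>0$ such that, if $\|\cK-\cK^0\|_{L^1}\le\eta$ and $\|\cK(t)\|\le B\la t\ra^{-b}$, then every bounded solution of $y=\cK\star y+\cS$ on an interval $[0,T]$ satisfies
\[
\sup\la t\ra^b\|y\|\le C\sup\la t\ra^b\|\cS\| .
\]
\end{lemma}

\begin{proof}
For small $\eta$, the theorem gives $\sup\|u\|\le C_0\sup\|u-\cK\star u\|$ for all bounded $u$ on $[0,T]$. Apply this to $u=my$, with $m(t)=(L+t)^b$. Then $u-\cK\star u-m\cS$ is bounded by $B\sup\|u\|$ times
\[
\int_0^t\la t-s\ra^{-b}\Big(\frac{m(t)}{m(s)}-1\Big)ds\lesssim\int_0^\infty\la s\ra^{-b}\min\Big\{1,\frac sL\Big\}ds+\int_0^\infty(L+s)^{-b}ds .
\]
The two terms come from the regions $t-s\le L+s$ and $t-s\ge L+s$. Both tend to $0$ as $L\to\infty$, so the error can be absorbed.
\end{proof}

\subsection{The homogeneous gas}
The next lemma is a variant of known results; compare \cite{LS2,Yo}.

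\begin{lemma}\label{lem:G}
We have $\|G(t)u\|_{L^2}\lesssim\la t\ra^{-5/2}\|u\|_{(0)}$. If $\|\sigma(t)\|_{(t)}\le1$ for all $t\ge0$, then
\[
\|(\sigma+G\star\sigma)(t)\|_{L^2}\lesssim\la t\ra^{-a}.
\]
\end{lemma}

\begin{proof}
Put $g(p)=f(|p|^2)$, and let $\check g$ be its inverse Fourier transform, regarded as a function of the radius. The symbol of $\chi_0(t)$ is
\[
-\frac{i}{(2\pi)^3}\int e^{-2itp\cdot k}\big(g(p-\tfrac k2)-g(p+\tfrac k2)\big)dp=-2\sin(t|k|^2)\,\check g(2t|k|).
\]
Thus $\chi_0\sw$ has symbol $|k|h_k(|k|t)$, where $h_k(s)=-2\hat w(k)|k|^{-1}\sin(s|k|)\check g(2s)$. We have $|h_k(s)|\lesssim\la k\ra^{-2}\la s\ra^{-5}$. The map $k\mapsto h_k\in L^1(\R_+)$ extends continuously to the compact space $\R^3\cup\{\infty\}$, with $h_\infty=0$.

For $k\in\R^3$, integration over the momenta orthogonal to $k$ gives $h_k(s)=-i\hat w(k)\int_\R e^{-isu}b_k(u)\,du$. Here $b_k$ is an odd Schwartz function, and $b_k(u)>0$ for $u>0$ because $f'<0$. This includes $k=0$, where the difference quotient of $g$ becomes a derivative. Therefore
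\[
\widetilde h_k(\lambda)=\hat w(k)\int_0^\infty\frac{2u\,b_k(u)}{\lambda^2-u^2}\,du .
\]
The integral is negative if $\lambda^2\le0$. Otherwise it is not real, where for real $\lambda$ we use Plemelj's formula. So $\widetilde h_k(\lambda)\ne1$ for $\im\lambda\ge0$.

Lemma \ref{lem:Volterra} with $b=5$ and compactness now show that the symbol of $G$ satisfies
\[
|G(t,k)|\lesssim|k|\la k\ra^{-2}\la t|k|\ra^{-5}.
\]
It follows that $\|G(t)\|\lesssim\la t\ra^{-1}$ and that $\|G(t,\cdot)\|_{L^2}\lesssim t^{-5/2}$. This gives the first claim. In $\int_0^tG(t-s)\sigma(s)\,ds$, use the first claim for $s\le t/2$ and the operator norm for $s\ge t/2$. The result is $O(\la t\ra^{-3/2}\log(2+t))$.
\end{proof}

\subsection{The effect of the impurity}

\begin{lemma}\label{lem:K}
For $t\ge0$ we have $\|K(t)V\|_{(t)}\lesssim\|V\|_{H^2}$. For each $t$, the operator $K(t):H^2\to L^2$ is compact and depends continuously on $n$ in norm.
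\end{lemma}

\begin{proof}
By linearity we may take $V$ real. Then
\[
\chi(t)V=2\im\rho[A_tV\gamma_nA_{-t}]+2\im\sum_je^{itE_j}\phi_j\,A_t[V,\gamma_n]\phi_j,
\]
and $\chi_0(t)V=2\im\rho[A_t^0V\gamma_fA^0_{-t}]$. By \eqref{disp} and \eqref{commutator}, the sum over $j$ is $O(\la t\ra^{-3/2}\|V\|_{H^2})$ in $\cE$. Next,
\begin{equation}\label{three}
A_tV\gamma_nA_{-t}-A_t^0V\gamma_fA_{-t}^0=X_1+X_2^*+X_3^*,
\end{equation}
where
\[
X_1=(A_t-A_t^0)V\gamma_fA^0_{-t},\quad X_2=\gamma_f(A_t-A_t^0)VA_{-t},\quad X_3=(\gamma_n-\gamma_f)A_tVA_{-t}.
\]
By Lemma \ref{lem:calculus}(a) with $s=2$ and by \eqref{local},
\[
\|\Lambda X_3\|_\cM\le\|\Lambda(\gamma_n-\gamma_f)\la x\ra^2\|_\cM\|\la x\ra^{-2}A_tV\|\lesssim\la t\ra^{-3/2}\|V\|_{H^2}.
\]
So \eqref{left}, applied at time $0$, handles $X_3$.

In $X_1$ and $X_2$ we insert
\[
A_t-A_t^0=-A_t^0P_b-i\int_0^tA^0_{t-s}V_nA_s\,ds .
\]
The terms containing $P_b$ are covered by \eqref{left}, since $\Lambda P_b$ and $\Lambda\gamma_fP_b$ have finite $\cM$ norm.

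The integrand in $X_1$ is $A^0_{t-s}C_1\Lambda^{-1}$, with
\[
C_1=V_n(A_s\Lambda^{-1})(\Lambda V\Lambda^{-1})(\Lambda^2\gamma_fA^0_{-t}).
\]
By \eqref{Leibniz} and \eqref{disp}, the product of the last three factors has norm $O(\la s\ra^{-3/2}\|V\|_{H^2})$ from $L^2$ to $L^\infty$. As $V_n\in\cE$, we get $\|C_1\|_\cM\lesssim\la s\ra^{-3/2}\|V\|_{H^2}$, and \eqref{right} applies.

The integrand in $X_2$ is $A^0_{t-s}C_2$, with
\[
\Lambda C_2=(\Lambda\gamma_fV_n\la x\ra^2)(\la x\ra^{-2}A_sV)A_{-t}.
\]
Since $\Lambda\gamma_f$ is convolution with a Schwartz function, the first factor has $\cM$ norm $O(\|V_n\|_{L^2_4})$. By \eqref{local}, $\|\Lambda C_2\|_\cM\lesssim\la s\ra^{-3/2}\|V\|_{H^2}$, and \eqref{left} applies. In both cases, integration in $s$ gives the claimed bound, because $\int_0^t\la t-s\ra^{-3/2}\la s\ra^{-3/2}ds\lesssim\la t\ra^{-3/2}$.

For compactness, let $V$ run through a sequence that tends weakly to $0$ in $H^2$. It is bounded in $L^\infty$ and tends to $0$ locally uniformly. Hence the operators $V$ and $(\Lambda V\Lambda^{-1})^*$ are uniformly bounded and tend to $0$ strongly. The sum over $j$ then tends to $0$ in $L^2$. Every other term was estimated by the $\cM$ norm of a product $CYB$, where $\|C\|_\cM<\infty$, $B$ is bounded, both are independent of $V$, and $Y$ is $V$ or $\Lambda V\Lambda^{-1}$. Each row of $CY$ tends to $0$ in $L^2$. Dominated convergence in $x$ and $s$ gives $K(t)V\to0$ in $L^2$.

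Finally, for fixed $t$, the operator $e^{-itH_n}$ is norm continuous in $n$ on $L^2$ and on $H^2$, by Duhamel's formula. Also $\gamma_n-\gamma_f$ is continuous in $\cH$, and $\phi_j^n$ is continuous in $\cX$. Continuity of $K(t)$ follows from \eqref{chi}, \eqref{trace} and \eqref{Leibniz}.
\end{proof}

\subsection{Strict absorption}
In this subsection $n=n^*$, so $H=H_*$ and $\gamma_n=f(H)$. The symbol of $\chi_0$ is integrable in $t$, uniformly in $k\neq 0$. Together with Lemma \ref{lem:K}, this shows that
\[
\widetilde\chi(\lambda)=\widetilde\chi_0(\lambda)+\widetilde K(\lambda):H^2\to L^2
\]
is bounded and strongly continuous on $\{\im\lambda\ge0\}$. For complex $V\in H^2$, let $\nu^c_V$ be the measure \eqref{nu} with its restriction to $(-\infty,0)^2$ removed. By \eqref{chi} and the spectral theorem, for $\im\lambda>0$,
\begin{equation}\label{Lehmann}
\begin{aligned}
\la V,\widetilde\chi(\lambda)V\ra&=\int\frac{f(E')-f(E)}{\lambda-(E-E')}\,d\nu_V^c\\
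&=\int_{E>E'}\frac{2(E-E')\big(f(E')-f(E)\big)}{\lambda^2-(E-E')^2}\,d\nu^c_V .
\end{aligned}
\end{equation}
The second equality uses the symmetry of $\nu_V^c$.

\begin{lemma}\label{lem:absorb}
Let $\tau\in\R\setminus\{0\}$ and $V\in H^2$. If $\im\la V,\widetilde\chi(\tau)V\ra=0$, then $V=0$.
\end{lemma}

\begin{proof}
By \eqref{Lehmann} we may assume $\tau>0$.

\emph{Step 1: all transition amplitudes vanish.} We claim that, for $u,v\in\cE$,
\begin{equation}\label{amplitude}
J(u,v):=\int_\R e^{-i\tau t}\la A_tv,VA_tu\ra\,dt=0 .
\end{equation}
Put $\delta_\eta(s)=\eta/(s^2+\eta^2)$. The hypothesis and \eqref{Lehmann} say that
\[
\int\delta_\eta(E-E'-\tau)\big(f(E')-f(E)\big)\,d\nu_V^c\to0\qquad\text{as }\eta\downarrow0 .
\]
The region $|E-E'-\tau|>\tau/2$ contributes $O(\eta)$. On its complement the integrand is nonnegative, and $f(E')-f(E)\ge c_L>0$ when $0\le E'\le L$.

Let $\mathcal L$ be the self-adjoint operator $X\mapsto[H,X]$ on $\HS$, and let $B=P_cV\mathbf 1_{[0,L]}(H)\in\HS$. The preceding remarks show that $\la B,\delta_\eta(\mathcal L-\tau)B\ra\to0$. Put $D=|P_cv\ra\la u|$. Since $2\delta_\eta(s)=\int e^{-\eta|t|-its}dt$, we have
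\[
2\la D,\delta_\eta(\mathcal L-\tau)D\ra\le\|u\|_{L^2}^2\int_\R|\la v,A_tv\ra|\,dt<\infty .
\]
By the Cauchy--Schwarz inequality, $\la D,\delta_\eta(\mathcal L-\tau)B\ra\to0$. As $\|\bar VA_tv\|_{L^2}\lesssim\la t\ra^{-3/2}$, this limit also equals $\frac12J(\mathbf 1_{[0,L]}(H)u,v)$. The same bound lets us send $L\to\infty$, which proves \eqref{amplitude}.

\emph{Step 2: fast particles are almost free.} Let $\hat u,\hat v\in C_c^\infty$, and put $u_p=e^{ip\cdot x}u$ and $v_p=e^{ip\cdot x}v$. Then $|A_s^0u_p|(x)=|A_s^0u|(x-2sp)$. By non-stationary phase, $|A_s^0u(x)|\lesssim\la x\ra^{-4}$ for $|x|\ge C|s|$. Separating the regions $|x|\le|sp|$ and $|x|\ge|sp|$, we find $\|V_*A_s^0u_p\|_{L^2}\lesssim\la sp\ra^{-4}$ for large $|p|$. Also $\|P_bu_p\|_{L^2}\lesssim|p|^{-1}$. Duhamel's formula therefore gives
\begin{equation}\label{fast}
\sup_t\|(A_t-A_t^0)u_p\|_{L^2}\lesssim|p|^{-1},
\end{equation}
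and the same for $v_p$. Let $J_0(p)=\int e^{-i\tau t}\la A_t^0v_p,VA_t^0u_p\ra\,dt$, which is bounded in $p$. By \eqref{amplitude} and \eqref{fast},
\[
|p|\,|J_0(p)|\lesssim\int_\R\big(\|VA_tv_p\|_{L^2}+\|VA_t^0u_p\|_{L^2}\big)\,dt .
\]
The $\cE$ norms of $u_p$ and $v_p$ do not depend on $p$, so the integrand is $O(\la t\ra^{-3/2})$ uniformly in $p$. For each $t\ne0$ it tends to $0$ as $|p|\to\infty$, by \eqref{fast} and because $V$ vanishes at infinity. Hence $|p|J_0(p)\to0$.

\emph{Step 3: recovering $V$.} Put $b(t)=\overline{A_t^0v}\,A_t^0u$. By Galilean invariance,
\[
J_0(p)=(2\pi)^{-3}\int_\R e^{-i\tau t}\int_{\R^3} e^{2itk\cdot p}\,\hat V(k)\,\hat b(t,-k)\,dk\,dt .
\]
Integrate against $\pi^{-3/2}L^{-2}e^{-|p|^2/L^2}dp$. By Step 2, the left side tends to $0$ as $L\to\infty$. After the substitution $t=s/L$, the right side becomes
\[
(2\pi)^{-3}\iint e^{-i\tau s/L}e^{-s^2|k|^2}\hat V(k)\,\hat b(s/L,-k)\,dk\,ds .
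\]
Now $\hat b$ is bounded and continuous, and $|k|^{-1}\hat V\in L^1$ because $V\in H^2$. By dominated convergence the limit is $\sqrt\pi\int(|\nabla|^{-1}V)\,\bar vu\,dx$. So the bounded function $|\nabla|^{-1}V$ has vanishing matrix elements on a dense subset of $L^2$. Therefore $V=0$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:linear}}
By Lemmas \ref{lem:G} and \ref{lem:K}, the kernel $\cK_n(t)$ is a compact operator on $\cY$, of norm $O(\la t\ra^{-a})$. It is weakly measurable with values in the separable space of compact operators, hence Bochner integrable. By the continuity statement in Lemma \ref{lem:K} and dominated convergence, $\cK_n\to\cK_{n^*}$ in $L^1$ as $n\to n^*$. In view of Lemma \ref{lem:Volterra} and the Fredholm alternative, it remains to show that $1-\widetilde\cK_{n^*}(\lambda)$ is injective for $\im\lambda\ge0$.

Let $(r,z)$ lie in its kernel, and put $\rho=r+Z$ and $V=\sw\rho$. We have $(1-\widetilde\chi_0\sw)(1+\widetilde G)=1$ as an identity of bounded multipliers. Hence \eqref{system} gives
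\begin{equation}\label{mode}
\rho=\widetilde\chi(\lambda)V+Z,\qquad(\lambda-\omega_{jl})z_{jl}=(n_l-n_j)V_{jl}.
\end{equation}
Pairing the first equation with $V$ yields
\begin{equation}\label{pair}
0\le\la\sw\rho,\rho\ra=\la V,\widetilde\chi(\lambda)V\ra+\sum_{j\ne l}z_{jl}\overline{V_{jl}} .
\end{equation}
Note that $\la\sw\rho,\rho\ra=0$ implies $V=0$. We distinguish three cases.

\smallskip\noindent
\textbf{Case 1 ($\im\lambda>0$).} By \eqref{mode}, the sum in \eqref{pair} restores the part of $\nu_V$ that was removed. The right side of \eqref{pair} is thus the last integral in \eqref{Lehmann}, with $\nu_V$ in place of $\nu_V^c$. If $\lambda^2<0$, this integral is nonpositive. If $\lambda^2\notin\R$, it is real only when it vanishes. In both situations $V=0$, and \eqref{mode} gives $z=0$ and $\rho=0$.

\smallskip\noindent
\textbf{Case 2 ($\lambda=0$).} Letting $\lambda\to0$ along the imaginary axis in \eqref{Lehmann} gives $\la V,\widetilde\chi(0)V\ra\le0$. The sum in \eqref{pair} equals $-\sum\omega_{jl}^{-1}(n_l-n_j)|V_{jl}|^2\le0$. Again $V=0$, $z=0$ and $\rho=0$.

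\smallskip\noindent
\textbf{Case 3 ($\lambda\in\R\setminus\{0\}$).} The sum in \eqref{pair} equals $\sum(\lambda-\omega_{jl})(n_l-n_j)^{-1}|z_{jl}|^2$, which is real. Lemma \ref{lem:absorb} gives $V=0$. Then $\rho=Z$, and $z_{jl}=0$ unless $\omega_{jl}=\lambda$. By non-degeneracy this happens for at most one pair $(j,l)$, and for that pair $z_{jl}\,\sw(\phi_j\phi_l)=0$. The product $\phi_j\phi_l$ is not identically zero, by unique continuation, and it decays exponentially. Its Fourier transform is therefore real analytic and nonzero almost everywhere. Since $\hat w>0$ on an open set, $z_{jl}=0$. \qed

\section{Bounds on the nonlinear terms}\label{sec:nonlinear}

\begin{proposition}\label{prop:nonlinear}
Let $n$ be near $n^*$, and let $Q$ solve \eqref{Qeq} on $[0,T]$ with $z_{jj}(T)=0$ for all $j$. Put
\[
\delta=\|Q(0)\|_\Sigma,\qquad M=\sup_{t\le T}\la t\ra^a\|y(t)\|_\cY,\qquad\beta=\delta+M,
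\]
and suppose that $\beta\lesssim1$. Then, on $[0,T]$,
\begin{gather}
\|Q(t)\|_\cH\lesssim\beta,\qquad\|P_cQ(t)\|_{L^2\to\cE'}\lesssim\beta\la t\ra^{-a},\qquad|z_{jj}(t)|\lesssim M\beta\la t\ra^{1-2a},\label{N1}\\
\|\cS(t)\|_\cY\lesssim(\delta+M\beta)\la t\ra^{-a}.\label{N2}
\end{gather}
\end{proposition}

\begin{proof}
We have $\|V(t)\|_{H^2}\lesssim\|\rho_Q(t)\|_{L^2}\lesssim M\la t\ra^{-a}$. So Lemma \ref{lem:scatter} gives the first bound in \eqref{N1}. It follows that
\[
\|V(t)Q(t)\|_{L^2\to\cE}+|q_{jl}(t)|\lesssim M\beta\la t\ra^{-a}.
\]
Also $\|Q(0)\|_{L^2\to\cE}\lesssim\delta$. We repeatedly use that the convolution of $\la t\ra^{-a}$ with itself is $O(\la t\ra^{-a})$. The second bound in \eqref{N1} now follows from \eqref{onesided}, \eqref{disp} and \eqref{commutator}.

For the diagonal entries, \eqref{zeq} and $Q\phi_j=u_j+\sum_lz_{lj}\phi_l$ give
\[
\partial_tz_{jj}=2\im\la V\phi_j,Q\phi_j\ra=2\im\Big(\la V\phi_j,u_j\ra+\sum_{l\ne j}V_{jl}z_{lj}\Big).
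\]
The term $l=j$ drops out because it is real. Thus $|\partial_tz_{jj}|\lesssim M\beta\la t\ra^{-2a}$. Integrating backward from $T$ proves the third bound in \eqref{N1}.

We turn to \eqref{N2}. By \eqref{left}, $\|S_0(t)\|_{(t)}\lesssim\delta$, so Lemma \ref{lem:G} bounds $S_0+G\star S_0$.

Next, write $S_1(t)=\int_0^t\sigma_s(t-s)\,ds$, with $\sigma_s(t')=2\im\rho[A_{t'}V(s)Q(s)A_{-t'}]$. By \eqref{left} and \eqref{Leibniz}, $\|\sigma_s(t')\|_{(t')}\lesssim M\beta\la s\ra^{-a}$. Lemma \ref{lem:G} then gives
\[
\|(S_1+G\star S_1)(t)\|_{L^2}\le\int_0^t\|(\sigma_s+G\star\sigma_s)(t-s)\|_{L^2}\,ds\lesssim M\beta\la t\ra^{-a}.
\]

For $S_2$, note that $\|U(s,t)-e^{i(t-s)H}\|\le\int_s^t\|V\|_{L^\infty}\lesssim M$. Hence \eqref{vj}, \eqref{disp} and \eqref{commutator} yield $\|v_j(t)\|_{\cE'}\lesssim(\delta+M\beta)\la t\ra^{-a}$. Since $\phi_j\in L^1\cap L^\infty$ and $2a-1\ge a$, we obtain
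\[
\|S_2(t)\|_\cE\lesssim(\delta+M\beta)\la t\ra^{-a}.
\]
The first estimate of Lemma \ref{lem:G} gives the same bound for $G\star S_2$ in $L^2$.

The remaining components of $\cS$ are $e_{jl}z_{jl}(0)-ie_{jl}\star q_{jl}$. They satisfy \eqref{N2} because $|e_{jl}(t)|=e^{-t}$.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

Let $\gamma(t)$ be the maximal solution with $\gamma(0)=\gamma_*+Q_0$. We first choose the reference state. Since $\phi_j^*$ is a normalized eigenvector of $\gamma_*$, the $C^1$ function $n\mapsto\la\phi_j^n,\gamma_*\phi_j^n\ra$ has a critical point at $n^*$. More precisely,
\begin{equation}\label{critical}
\la\phi_j^n,\gamma_*\phi_j^n\ra-n_j^*=\la\phi_j^n-\phi_j^*,(\gamma_*-n_j^*)(\phi_j^n-\phi_j^*)\ra=O(|n-n^*|^2).
\end{equation}
By the implicit function theorem, whenever $\|\gamma(T)-\gamma_*\|$ is small there is a unique $n=n(T)$ near $n^*$ such that
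\[
\la\phi_j^n,\gamma(T)\phi_j^n\ra=n_j,\qquad j=1,\dots,N .
\]
It is continuous in $T$ and satisfies $|n(T)-n^*|\lesssim\|\gamma(T)-\gamma_*\|$. For this $n$, the perturbation $Q=\gamma-\gamma_n$ has $z_{jj}(T)=0$. Let $M(T)$ be the corresponding quantity $M$ of Proposition \ref{prop:nonlinear}, and put
\[
\Theta(T)=M(T)+\sup_{t\le T}\|\gamma(t)-\gamma_*\|_\cH .
\]
The function $\Theta$ is continuous as long as it is small, and $\Theta(0)\lesssim\epsilon$.

We claim that there are $\eta,C_1>0$ such that, if $\epsilon\le\eta$ and $\Theta(T)\le\eta$, then $\Theta(T)\le C_1\epsilon$. By Proposition \ref{prop:stat}(b),
\[
\delta=\|Q_0+\gamma_*-\gamma_n\|_\Sigma\lesssim\epsilon+|n-n^*| .
\]
By \eqref{critical},
\begin{equation}\label{nshift}
n_j-n_j^*=\la\phi_j^n,Q_0\phi_j^n\ra-z_{jj}(0)+O(|n-n^*|^2).
\end{equation}
By \eqref{N1} we have $|z_{jj}(0)|\lesssim M(\delta+M)$. For small $\eta$, these estimates give $|n-n^*|+\delta\lesssim\epsilon+M^2$. On the other hand, Proposition \ref{prop:linear} and \eqref{N2} give $M\lesssim\delta+M(\delta+M)$. Hence, for small $\eta$,
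\begin{equation}\label{closed}
M+\delta+|n-n^*|\lesssim\epsilon .
\end{equation}
Together with the first bound in \eqref{N1}, this proves the claim.

Take $\epsilon_0$ small compared with $\eta/C_1$. By continuity, $\Theta(T)\le C_1\epsilon$ on the whole interval of existence. The solution is therefore global, and \eqref{closed} holds for every $T$.

Choose $T_m\to\infty$ such that $n(T_m)$ converges, and call the limit $n^+$. For each fixed $t$, the quantities in \eqref{N1} and in the definition of $M$ are continuous in $n$. So the estimates pass to the limit. For $Q=\gamma-\gamma_{n^+}$ and all $t\ge0$ we obtain
\[
\|\rho_Q(t)\|_{L^2}+\sum_{j,l}|z_{jl}(t)|+\|P_cQ(t)\|_{L^2\to\cE'}\lesssim\epsilon\la t\ra^{-a},\qquad|z_{jj}(0)|\lesssim\epsilon^2 .
\]
We have $Q=P_cQ+(P_cQP_b)^*+P_bQP_b$, and $\la x\ra^{-2}$ maps $\cE'$ to $L^2$. This proves \eqref{damping}. Lemma \ref{lem:scatter} gives \eqref{scattering}. Finally, \eqref{nshift} and $\|\phi_j^{n^+}-\phi_j^*\|_{L^2}\lesssim\epsilon$ give \eqref{occupation}. Negative times follow by time reversal. \qed

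\end{document}
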